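\documentclass[12pt,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator*{\hocolim}{hocolim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
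\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}

\begin{document}

\title[Fiberwise Positive Scalar Curvature over Arbitrary Bases]{A Splitting Formula for Madsen--Tillmann Spectra and Fiberwise Positive Scalar Curvature over Arbitrary Bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a family existence theorem of Gromov--Lawson type with no restriction on the base. Let $Z$ be a closed non-orientable manifold of dimension at least six with fundamental group $\Z/2$ and non-spin universal cover. Then every smooth bundle with fiber $Z$ carries a fiberwise metric of positive scalar curvature, and the action of $\Diff(Z)$ on the space of such metrics is trivial up to coherent homotopy. In particular, Song's family band width conjecture holds for these fibers. The proof combines parametrized surgery with a splitting formula that rests on Kuhn's solution of the Whitehead conjecture.
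\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

The theory of positive scalar curvature (PSC) consists of obstructions and of theorems that produce metrics when the obstructions vanish. The basic existence theorem is due to Gromov and Lawson \cite{GL}: every simply connected closed non-spin manifold of dimension at least five has a PSC metric. Stolz \cite{Stolz} settled the spin case.

For a fiber bundle $N\to B$, one asks for a \emph{fiberwise PSC metric}, that is, a Euclidean metric on the vertical tangent bundle whose restriction to every fiber has PSC. Here the theory consists mostly of obstructions. The family index shows that such a metric need not exist even if the fiber admits PSC \cite{Hitchin,HSS,KKR}. Extending a conjecture of Gromov \cite{Gromov}, Song proposed that every failure of existence should be visible on bands.

\begin{conj}[{\cite[Conjecture 0.2]{Song}}]\label{SongConj}
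Let $N\to B$ be a fiber bundle whose base and fiber are connected closed manifolds, with fiber dimension $d\geqslant2$, $d\neq4$. Assume that $N$ has no fiberwise PSC metric. Then every metric $g$ on $N\times[-1,1]$ with fiberwise scalar curvature at least $\sigma>0$ satisfies
\begin{equation}
\mathrm{dist}_g\{N\times\{-1\},N\times\{1\}\}\leqslant2\pi\sqrt{\frac{d}{(d+1)\sigma}}.
\end{equation}
\end{conj}

Song proved this for bundles with infinite family $\widehat A$-area; see \cite{Chen} for related work on foliations. Such arguments require a nonzero index. For the remaining bundles, the conjecture asserts that a wide band forces a fiberwise PSC metric to exist. This leads to the question behind it: \emph{is there a Gromov--Lawson existence theorem for families?}

Write $\mR^+(Z)$ for the space of PSC metrics on $Z$. For closed orientable $Z$ of dimension two or three, this space is empty or contractible \cite{BK}, which answers the question. In higher dimensions, the known constructions need special bundles or special bases. They apply when the structure group acts by isometries, or when there is a suitable fiberwise Morse function \cite{BHSW}. Frenck \cite{Frenck} treated bundles over the circle. Ebert and Randal-Williams \cite{ERW} showed that, for manifolds which are $2$-connected relative to their boundary, the action of diffeomorphisms on PSC metrics factors through a Madsen--Tillmann spectrum. They deduced finiteness results over spheres when the rational Pontryagin classes vanish. Li \cite{Li} recently constructed fiberwise PSC metrics on certain bundles over $S^8$. To our knowledge, no closed manifold $Z$ of dimension at least four was known for which all $Z$-bundles have fiberwise PSC metrics.

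Our main theorem provides a large class of such manifolds.

\begin{thm}\label{MainTheorem}
Let $Z$ be a connected closed non-orientable manifold of dimension $d\geqslant6$ with $\pi_1(Z)=\Z/2$, whose universal cover is not spin. Then:
\begin{itemize}
\item[$(a)$] Every smooth fiber bundle $N\to B$ with fiber $Z$, over a manifold $B$ of any dimension, admits a fiberwise PSC metric.
\item[$(b)$] The fibration
$$E\Diff(Z)\times_{\Diff(Z)}\mR^+(Z)\longrightarrow B\Diff(Z)$$
is fiberwise weakly equivalent to the product $B\Diff(Z)\times\mR^+(Z)$.
\end{itemize}
In particular, Conjecture \ref{SongConj} holds for these fibers, because its hypothesis is never satisfied.
\end{thm}

\begin{ex}
The assumptions say that the Gauss map $Z\to BO$ is $2$-connected, just as those of Gromov and Lawson say that the map to $BSO$ is $2$-connected. They hold for $\RP^2\times Y$ whenever $Y$ is simply connected and non-spin. They are preserved by connected sum with any simply connected manifold.
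\end{ex}

For simply connected fibers of even dimension, one blow-up is therefore enough to make the Gromov--Lawson theorem hold in families.

\begin{cor}\label{BlowUp}
Let $N\to B$ be a smooth bundle whose fiber is closed, simply connected, non-spin and of even dimension at least six. Then the real blow-up of $N$ along any smooth section admits a fiberwise PSC metric.
\end{cor}

Part $(b)$ also determines the observer moduli space in terms of $\mR^+(Z)$. Let $\Diff_x(Z)$ be the group of diffeomorphisms that fix $x\in Z$ and act trivially on $T_xZ$.

\begin{cor}\label{Moduli}
For $Z$ as in Theorem \ref{MainTheorem}, every orbit map $\Diff(Z)\to\mR^+(Z)$ is trivial on all homotopy groups, and there is a weak equivalence
$$\mR^+(Z)/\Diff_x(Z)\simeq B\Diff_x(Z)\times\mR^+(Z).$$
\end{cor}

The classical existence proofs have two steps: PSC is a bordism invariant, and the bordism group has PSC generators. For families, the bordism group is replaced by the cohomology of $B$ with coefficients in the Madsen--Tillmann spectrum $MT(d)$. These groups are not known; already for $d=1$ they include the stable homotopy groups of $\RP^\infty_{-1}$. The central point of this paper is that generators can be found without computing the groups. Our splitting formula (Theorem \ref{Splitting}) writes every class as a sum of transfers along bundles of round spheres and bundles of products of real projective planes. Modulo the projective planes, $MT(d)$ reduces to one stage of the symmetric product filtration of the Eilenberg--MacLane spectrum $H\F_2$. Kuhn's theorem \cite{Kuhn} then says that the sphere bundles account for what is left.

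Several ideas come from earlier work. The use of projective plane bundles goes back to Stolz \cite{Stolz}; see \cite{Fuhring} for $\CP^2$ and $\RP^2$, and \cite{EW} for an application to spaces of metrics. Kashiwabara and Zare \cite{KZ}, building on Mitchell and Priddy \cite{MP}, split the symmetric product stage off $MT(d)$, related it to the Whitehead conjecture, and identified the complementary summand for $d=2$. Here we need to show, for every $d$, that a complementary summand comes from bundles with PSC fibers. Our surgery spaces are modeled on those of Madsen and Weiss \cite{MW}. The family form of bordism invariance (Theorem \ref{FiberTheorem}) is related to \cite{ERW,Perlmutter}, and its proof uses contractible spaces of surgery data in the manner of \cite{GRW}.

\begin{rmk}
Non-orientability is essential to our method. We do not know whether the blow-up in Corollary \ref{BlowUp} can be omitted, and we do not prove Conjecture \ref{SongConj} for other fibers.
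\end{rmk}

Section \ref{Section1} introduces the surgery spaces and proves bordism invariance in families. Section \ref{Section2}, which is independent of it, establishes the splitting formula. Section \ref{Section3} combines the two to prove Theorem \ref{MainTheorem} and its corollaries. A general position lemma and an algebraic lemma are proved in the appendix.

\section{Surgery Spaces and Families of PSC Metrics}\label{Section1}

In this section $d\geqslant5$. Manifolds are compact, unoriented and collared, and metrics are products near the boundary. We regard topological categories as $\infty$-categories \cite{Lurie} and write $|\cdot|$ for the classifying space. An equivalence of spaces means a weak homotopy equivalence.

\subsection{Manifolds with Surgery Sites}
Fix a concave function $f$ that equals $\sin r$ near $0$ and is eventually equal to $1$. It defines the \emph{torpedo metric} $dr^2+f(r)^2g_{S^{c-1}}$ on the disc $D^c$. This metric is $O(c)$-invariant, cylindrical near the boundary and nonnegatively curved, and it has PSC for $c\geqslant3$. We use Chernysh's strengthening of the Gromov--Lawson surgery theorem.

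\begin{thm}[{see \cite[Section 1]{EF}}]\label{GLC}
Let $W$ be a compact manifold.
\begin{itemize}
\item[$(a)$] The restriction map $\mR^+(W)\to\mR^+(\partial W)$ is a Serre fibration.
\item[$(b)$] Let $Q$ be closed and $c\geqslant3$. Let $h$ be a PSC metric on $Q\times D^c$ which is the product of a metric on $Q$ and a rescaled torpedo metric. If $Q\times S^{c-1}$ is a union of components of $\partial W$, then extension by $h$ is an equivalence from the space of PSC metrics on $W$ matching $h$ to the space of PSC metrics on $W\cup(Q\times D^c)$. Here any PSC metric may be prescribed on the remaining boundary.
\end{itemize}
\end{thm}

A \emph{site} is a pair $(V,V')$ of Euclidean spaces with $\dim V+\dim V'=d+1$. Its \emph{link} is $S(V)\times S(V')$, with the product of the unit round metrics. Its two \emph{fillings} are
$$S(V)\times D(V')\quad\text{and}\quad D(V)\times S(V').$$
Each carries the product of a round and a torpedo metric. This has PSC, because $V$ or $V'$ has dimension at least three. The \emph{codimension} of a filling is the dimension of its disc factor. We allow $V=0$ or $V'=0$; then the link is empty and the fillings are $\emptyset$ and $S^d$.

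\begin{defn}
Let $M$ be a closed $(d-1)$-manifold. An object of the topological category $\mS(M)$ is a $d$-manifold $W$, together with a finite set of sites and an identification of $\partial W$ with the disjoint union of $M$ and their links. A morphism $W\to W'$ consists of a choice of fillings for some of the sites of $W$, and an isomorphism of the filled object with $W'$. Isomorphisms are diffeomorphisms relative to $M$ with compatible isometries of the sites.

For $g\in\mR^+(M)$, let $\mR_g(W)$ be the space of PSC metrics on $W$ that restrict to $g$ on $M$ and to the standard metrics on the links. Extension over the fillings makes $\mR_g$ a functor on $\mS(M)$. Set
\begin{equation}
\mW(M)=|\mS(M)|,\qquad\mW^+(M,g)=\hocolim_{\mS(M)}\mR_g.
\end{equation}
We omit $M$ and $g$ when $M$ is empty.
\end{defn}

By Morse theory, the path components of $\mW(M)$ are the bordism classes, relative to $M$, of manifolds bounded by $M$.

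Call $W$ \emph{good} if it is connected, $w_1\colon\pi_1(W)\to\Z/2$ is an isomorphism, and $w_2$ is nonzero on $\pi_2(W)$. The fibers in Theorem \ref{MainTheorem} are the good closed manifolds. The aim of this section is the following statement.

\begin{thm}\label{FiberTheorem}
If $W\in\mS(M)$ is good, then the natural map from $\mR_g(W)$ to the homotopy fiber of $\mW^+(M,g)\to\mW(M)$ over $W$ is an equivalence.
\end{thm}

\subsection{Surgery Maps}
Let $\mF$ be a functor from $\mS(M)$ to spaces that inverts all fillings of codimension at least three, that is, sends them to equivalences. By Theorem \ref{GLC}, $\mR_g$ is such a functor. Let $i\leqslant2$, let $\Lambda$ be a finite set, and let
$$e\colon\Lambda\times S^i\times D^{d-i}\longrightarrow\mathrm{int}\,W$$
be an embedding. Removing the open tubes gives an object $W\setminus e$ with new sites $(\R^{i+1},\R^{d-i})$. Filling these in the other way gives the surgered object $W^e$. The \emph{surgery map} is
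\begin{equation}\label{SurgeryMap}
\mF(W)\xleftarrow{\ \simeq\ }\mF(W\setminus e)\longrightarrow\mF(W^e).
\end{equation}
It is natural in $\mF$, and the surgery maps of disjoint embeddings commute up to homotopy. For $i=-1$, a surgery adds a component $S^d$.

An $(i-1)$-surgery is \emph{trivial} if, for some decomposition $W=W\#S^d$, it is isotopic to the surgery along the standard $S^{i-1}\times D^{d-i+1}\subset S^d$. It produces $W\#(S^i\times S^{d-i})$, and is cancelled by the $i$-surgery along the first factor. The next lemma is a simple case of Walsh's handle cancellation for PSC metrics \cite{Walsh}.

\begin{lemma}\label{Cancel}
For $i=0,1,2$, a trivial $(i-1)$-surgery followed by the cancelling $i$-surgery induces an equivalence on $\mR_g$.
\end{lemma}

\begin{proof}
The union of the two fillings of a site is a sphere, and its metric is isotopic through PSC metrics to a round one. Indeed, both are doubly warped products $dt^2+\alpha^2g_{S^p}+\beta^2g_{S^q}$, with $\alpha$ concave and increasing and $\beta$ concave and decreasing. After rescaling to a common interval, linear interpolation of $\alpha$ and $\beta$ preserves PSC. In particular, the double of a torpedo is isotopic to a round metric.

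For $i=0$, the map in question is the connected sum with the round sphere, which we replace by the doubled torpedo. On metrics that are a torpedo on a given disc, this map only lengthens the neck of the torpedo. It is therefore an equivalence by Theorem \ref{GLC}.

For $i=1,2$, the two surgeries commute with the connected sum. By the case $i=0$, it suffices to show that they take the round metric on $S^d$ to a metric isotopic to a round one. Deform the round metric to the standard metric on $(S^{i-1}\times D^{d-i+1})\cup(D^i\times S^{d-i})$. The first surgery gives $S^i\times S^{d-i}$, with a doubled torpedo on the first factor and the round metric on the second. Through product metrics, make the first factor round and then make the second a doubled torpedo. The second surgery now gives the union of the two fillings of a site.
\end{proof}

For $i=0,1$, let $\Conf_i(W)$ be the $\infty$-category of embeddings $e$ as above. Its morphisms $e\subset e'$ are injections of index sets under which $e'$ restricts to $e$. Precisely, it is the Grothendieck construction of the presheaf of embedding spaces on the category of finite sets and injections.

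\begin{lemma}\label{Cofinal}
Let $\mU\subset\Conf_i(W)$ be a nonempty full subcategory that is closed under isotopy and under enlargement. Then $|\mU|$ is weakly contractible, and restriction to $\mU$ preserves homotopy colimits.
\end{lemma}

The proof is given in the appendix.

Let $\mA_i(W)$ be the twisted arrow category of $\Conf_i(W)$. Its objects are pairs $e\subset e'$, and a morphism enlarges $e$ and shrinks $e'$. Performing the surgeries in $e$ and leaving sites at the other tubes of $e'$ defines a functor $\mA_i(W)\to\mS(M)$. Put
\begin{equation}
L_i\mF(W)=\hocolim_{\mA_i(W)}\mF.
\end{equation}
Morphisms of $\mS(M)$ are in particular embeddings, so $L_i\mF$ is again a functor on $\mS(M)$. The empty configuration gives a map $\mF\to L_i\mF$, natural in $\mF$.

The projection $\mA_i(W)\to\Conf_i(W)$, $(e\subset e')\mapsto e$, is a cartesian fibration whose fibers have terminal objects. Hence it is the localization at the morphisms that shrink $e'$, and $\mF$ inverts these. So the surgery maps make $e\mapsto\mF(W^e)$ a functor on $\Conf_i(W)$, with homotopy colimit $L_i\mF(W)$. Lemma \ref{Cofinal} now gives the following rule.

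\begin{itemize}
\item[$(*)$] If $\mU$ is as in Lemma \ref{Cofinal} and $\mF(W^e)\to\mF(W^{e'})$ is an equivalence for all $e\subset e'$ in $\mU$, then $\mF(W^e)\to L_i\mF(W)$ is an equivalence for every $e\in\mU$.
\end{itemize}

In particular, $\mF\to L_i\mF$ is an equivalence if $\mF$ is \emph{locally constant}, meaning that it inverts all morphisms.

\begin{proof}[Proof of Theorem \ref{FiberTheorem}]
We make $\mR_g$ locally constant without changing it on good objects.

\emph{Step 1: codimension two.} Call an object \emph{reduced} if, on each component, $w_1$ is injective on $\pi_1$ and $w_2$ is nonzero on $\pi_2$. Every object can be made reduced by $1$-surgeries. One kills the finitely generated group $\ker w_1$, and then performs a surgery with the nontrivial framing on a small circle in each component.

Let $W$ be reduced. A framed circle in $W$ is orientation preserving, hence null-homotopic. Since $w_2$ is nonzero on $\pi_2$, its lift to the frame bundle is null-homotopic as well. Thus every $1$-surgery on $W$ is trivial, and its result is reduced. The fillings involved in the cancelling $2$-surgery have codimensions $d-2$ and $3$, so that surgery induces an equivalence on $\mR_g$. By Lemma \ref{Cancel}, so does the $1$-surgery.

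Let $\mF_1=L_1\mR_g$. By $(*)$, for every object $W$ we have
\begin{equation}\label{F1}
\mR_g(W^e)\xrightarrow{\ \simeq\ }\mF_1(W)\quad\text{whenever $W^e$ is reduced.}
\end{equation}
A filling of codimension at least three takes reduced objects to reduced objects, and $\mR_g$ inverts it. The same holds for a filling of codimension two of a reduced object, since it differs by a $1$-surgery from the opposite filling, which has codimension $d-1$. Applying \eqref{F1} with the same $e$ to the source and the target, we see that $\mF_1$ inverts all fillings of codimension at least two.

\emph{Step 2: codimension one.} Let $W$ be connected and non-orientable. Its frame bundle is connected, so every $0$-surgery on $W$ is trivial. We claim that it induces an equivalence on $\mF_1$. Since all $1$-surgeries induce equivalences on $\mF_1$, we may assume that $W$ is reduced, and we may compose with the cancelling $1$-surgery. The claim then follows from \eqref{F1} and Lemma \ref{Cancel}.

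Let $\mF_0=L_0\mF_1$. Every nonempty $W$ can be made connected and non-orientable by $0$-surgeries $e$, and for such $e$ the rule $(*)$ gives $\mF_1(W^e)\simeq\mF_0(W)$. Fillings of positive codimension preserve the class of connected non-orientable objects, and $\mF_1$ inverts them on this class. As in Step 1, $\mF_0$ inverts all fillings of positive codimension of nonempty objects. Moreover, $\mR_g\to\mF_0$ is an equivalence on good objects.

\emph{Step 3: codimension zero.} We claim that adding a sphere to a nonempty $W$ induces an equivalence on $\mF_0$. By Step 2, we may first make $W$ good by $0$- and $1$-surgeries, and we may compose with the cancelling $0$-surgery. Then Lemma \ref{Cancel} applies again. So $\mF_0$ inverts all morphisms between nonempty objects.

Define $L\mF(W)=L_0L_1\mF(W\sqcup S^d)$, for $\mF=\mR_g$ or $\mF$ locally constant. The $(-1)$-surgery gives a natural map $\mF\to L\mF$, which is an equivalence in the locally constant case. We have shown that $L\mR_g$ is locally constant, and that $\mR_g\to L\mR_g$ is an equivalence on good objects.

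\emph{Step 4: conclusion.} Let $\ov\mR(W)$ be the homotopy fiber in the theorem. The map $\mR_g\to\ov\mR$ is the initial map from $\mR_g$ to a locally constant functor. We obtain maps
$$\ov\mR\xrightarrow{\ \alpha\ }L\mR_g\longrightarrow L\ov\mR\simeq\ov\mR$$
under $\mR_g$, whose composite is homotopic to the identity by the universal property. So $\alpha$ has a left inverse. At a good object it also has a right inverse, because $\mR_g\to\ov\mR\to L\mR_g$ is an equivalence there. Hence both $\alpha$ and $\mR_g\to\ov\mR$ are equivalences at good objects.
\end{proof}

\section{Splitting Formula}\label{Section2}

Let $MT(n)=BO(n)^{-\gamma_n}$ be the Thom spectrum of the negative of the universal bundle. Direct sums give homotopy associative and commutative products
$$\mu\colon MT(m)\wedge MT(n)\longrightarrow MT(m+n).$$
We write $X_+$ also for the suspension spectrum of $X$ with a disjoint base point.

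Let a compact Lie group $G$ act on a closed $m$-manifold $F$, with $m\leqslant d$. The Pontryagin--Thom construction for $EG\times_GF\to BG$ gives a map $t_F\colon BG_+\to MT(m)$, and hence a \emph{transfer}
\begin{equation}
T_F=\mu\circ(t_F\wedge\Id)\colon BG_+\wedge MT(d-m)\longrightarrow MT(d).
\end{equation}
We use two kinds of transfers. For $1\leqslant i\leqslant d/2$, let $T_i$ be the transfer of $F=(\RP^2)^i$ with the action of $G_i=SO(3)\wr\Sigma_i$. Let $\partial$ be the transfer of $F=S^d$ with the action of $O(d+1)$. It is part of the cofiber sequence \cite[Section 3]{GMTW}
\begin{equation}\label{Cofiber}
MT(d+1)\longrightarrow BO(d+1)_+\xrightarrow{\ \partial\ }MT(d)\longrightarrow\Sigma MT(d+1).
\end{equation}

\begin{thm}[Splitting formula]\label{Splitting}
Let $d\geqslant1$ and let $B$ be any CW complex. Every map of spectra $u\colon B_+\to MT(d)$ can be written as
\begin{equation}
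u=\partial\circ v_0+\sum_{1\leqslant i\leqslant d/2}T_i\circ v_i,
\end{equation}
with $v_0\colon B_+\to BO(d+1)_+$ and $v_i\colon B_+\to(BG_i)_+\wedge MT(d-2i)$.
\end{thm}

For two maps into $MT(d)$, write $f\equiv f'$ if $f-f'$ is a sum of maps that factor through the $T_i$. This relation is preserved by precomposition, and by multiplication with a map into another $MT(n)$.

\subsection{Reduction to Line Bundles}
Put $P=MT(1)$. Its integral homology groups are $\Z/2$ or zero. Cohomology has coefficients in $\F_2$. Writing the Thom class as the inverse of the Euler class, we have
\begin{equation}
H^*(P^{\wedge n})=H_n:=(x_1\cdots x_n)^{-1}\F_2[x_1,\dots,x_n].
\end{equation}
The product $\mu\colon P^{\wedge n}\to MT(n)$ identifies $H^*(MT(n))$ with the symmetric elements of $H_n$. The subspace $H^*(BO(n))$ consists of the symmetric polynomials.

\begin{lemma}\label{RankTwo}
There is a map $s\colon MT(2)\to P\wedge P$ with $\mu s\equiv\Id$ and
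\begin{equation}\label{sFormula}
(s^*\phi)(x,y)=\phi(x+y,x)+\phi(x+y,y).
\end{equation}
\end{lemma}

\begin{proof}
The projective bundle of $\gamma_2$ is $Y=BO(1)^2\to BO(2)$. Over $Y$ we have $\gamma_2=\ell_1\oplus\ell_2$, and the vertical tangent bundle is $\ell_3=\ell_1\otimes\ell_2$. Let $s_0$ be the composite
$$MT(2)\longrightarrow Y^{-\ell_1-\ell_2-\ell_3}\longrightarrow Y^{-\ell_3-\ell_1}\cong P\wedge P$$
of the Pontryagin--Thom map and the zero section of $\ell_2$. Integration over the fiber sends $h(x,y)$ to $(h(x,y)+h(y,x))/(x+y)$. Hence $s_0$ satisfies \eqref{sFormula}.

The universal $\RP^2$-bundle is $BO(2)\to BSO(3)$, with vertical tangent bundle $\gamma_2\otimes\det\gamma_2\cong\gamma_2$. Let $c$ be the composite $MT(2)\to BO(2)_+\to BSO(3)_+$. Then $cT_1$ is the Becker--Gottlieb transfer \cite{BG} followed by the projection. It induces multiplication by $\chi(\RP^2)=1$ on integral homology. After inverting $2$, the spectrum $P$ vanishes and both maps defining $c$ are equivalences. So $a=\mu s_0+T_1c$ is an equivalence after inverting $2$.

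The diagonal subgroup of $SO(3)$ has three fixed points on $\RP^2$, with weights $\{x,y\}$, $\{x+y,x\}$ and $\{x+y,y\}$. The localization formula gives
$$\big((T_1c)^*\phi\big)(x,y)=\phi(x,y)+\phi(x+y,x)+\phi(x+y,y).$$
Thus $a$ induces the identity on mod $2$ cohomology. As $MT(2)$ is bounded below and of finite type, $a$ is an equivalence. Take $s=s_0a^{-1}$.
\end{proof}

\begin{prop}\label{Lines}
For every $d\geqslant1$ there is a map $r\colon MT(d)\to P^{\wedge d}$ with $\mu r\equiv\Id$.
\end{prop}

\begin{proof}
We use induction on $d$, the case $d=1$ being trivial. Write $d=2n+\epsilon$ with $n\geqslant1$ and $\epsilon\in\{0,1\}$. Let $\Pi_n(X)=(X^{\wedge n})_{h\Sigma_n}$ denote the extended power. It takes the Thom spectrum of a virtual representation of $G$ to the corresponding Thom spectrum over $B(G\wr\Sigma_n)$ \cite[Chapter IX]{LMS}.

The group $(O(2)\wr\Sigma_n)\times O(\epsilon)$ is the normalizer of a maximal torus in $O(d)$, so its coset space has Euler characteristic one. The Becker--Gottlieb transfer, twisted by $-\gamma_d$, shows that
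$$\Pi_n(MT(2))\wedge MT(\epsilon)\longrightarrow MT(d)$$
has a right inverse. By Lemma \ref{RankTwo}, so does $(T_1,\mu)\colon BSO(3)_+\vee(P\wedge P)\to MT(2)$. Applying $\Pi_n$, we find that
\begin{equation}\label{Wedge}
\bigvee_{i=0}^n(BG_i)_+\wedge\Pi_{n-i}(P\wedge P)\wedge MT(\epsilon)\longrightarrow MT(d)
\end{equation}
has a right inverse.

The Pontryagin--Thom collapse of a product is the smash product of the collapses, equivariantly under permutations. Hence the summand of \eqref{Wedge} with index $i\geqslant1$ maps through $T_i$. The summand with index $0$ is the Thom spectrum of $-\gamma_d$ over the classifying space of
$$\big((O(1)\times O(1))\wr\Sigma_n\big)\times O(\epsilon).$$
This group preserves the span of the first coordinate axes of the $n$ planes. So it is conjugate into $O(n)\times O(n+\epsilon)$, and that summand maps through $MT(n)\wedge MT(n+\epsilon)$. The induction hypothesis applies to both factors.
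\end{proof}

\subsection{Symmetric Products and Sphere Bundles}
Let $Sp^m$ be the $m$-th symmetric product of the sphere spectrum, localized at $2$. Put $D(0)=Sp^1$. For $n\geqslant1$, let $D(n)$ be the cofiber of the diagonal $Sp^{2^{n-1}}\to Sp^{2^n}$; its homology groups are finite $2$-groups. The $D(n)$ filter $H\F_2$. Put $X_n=\Sigma^{-n}D(n)$ and $M(0)=X_0$, and define $M(n+1)$ by the cofiber sequence
\begin{equation}\label{CofiberD}
X_{n+1}\longrightarrow M(n+1)\xrightarrow{\ \delta\ }X_n\longrightarrow\Sigma X_{n+1}.
\end{equation}
We need the following known results. Recall that a sequence $I=(a_1,\dots,a_n)$ of nonnegative integers is \emph{admissible} if $a_i\geqslant2a_{i+1}$ for all $i<n$.

\begin{thm}\label{Known}
\begin{itemize}
\item[$(a)$] \textup{(Mitchell--Priddy \cite{MP}.)} The operations $\Sq^I$, for admissible $I=(a_1,\dots,a_n)$, take the bottom class of $X_n$ to a basis of $H^*(X_n)$. They take $(x_1\cdots x_n)^{-1}$ to linearly independent elements of $H_n$.
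\item[$(b)$] \textup{(The mod $2$ Whitehead conjecture; Kuhn \cite{Kuhn}, see also \cite{KP}.)} For every pointed CW complex $Y$, the complex
$$\cdots\longrightarrow M(2)\longrightarrow M(1)\longrightarrow M(0)\longrightarrow H\F_2$$
obtained from \eqref{CofiberD} becomes exact after applying $[\Sigma^\infty Y,-]$.
\end{itemize}
\end{thm}

We use $(b)$ in the following form.
\begin{itemize}
\item[$(**)$] A map $f\colon\Sigma^\infty Y\to X_n$ that vanishes on $H^{-n}$ factors through $\delta$.
\end{itemize}
For $n=0$ this is exactness at $M(0)$. For $n\geqslant1$ the hypothesis is automatic, and the image of $f$ in $M(n)$ is a cycle, hence a boundary. After subtracting a map that factors through $\delta$, we may therefore assume that $f$ comes from a map $\Sigma^\infty\Sigma Y\to X_{n-1}$. By induction this map factors through $\delta$, so the corrected $f$ is zero.

Let $\Phi_n\subset H_n$ be the space of symmetric elements that satisfy, if $n\geqslant2$,
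\begin{equation}\label{ThreeTerm}
\phi(x_1,x_2,x_3,\dots)=\phi(x_1+x_2,x_1,x_3,\dots)+\phi(x_1+x_2,x_2,x_3,\dots).
\end{equation}
Let $\sigma_i\in GL_n(\F_2)$ interchange $x_i$ and $x_{i+1}$, and let $u_i$ substitute $x_i+x_{i+1}$ for $x_i$. In the group ring over $\F_2$, put
$$\varepsilon_i=(1+\sigma_i)(1+u_i),\qquad\varepsilon=\varepsilon_{i_1}\cdots\varepsilon_{i_l},$$
where $\sigma_{i_1}\cdots\sigma_{i_l}$ is a reduced word for the longest permutation in $\Sigma_n$.

Let $\tau$ be the self-map of $P\wedge P$ that interchanges the two line bundles, and put $e=s\mu+\Id-\tau$. Let $e_i$ be the self-map of $P^{\wedge n}$ given by $e$ on the factors $i$ and $i+1$. By Lemma \ref{RankTwo} and $\mu\tau=\mu$,
\begin{equation}\label{ei}
e_i^*=\varepsilon_i,\qquad\mu e_i\equiv\mu.
\end{equation}
In particular, the $\varepsilon_i$ preserve $H_n$.

\begin{lemma}\label{Algebra}
The operator $\varepsilon$ is a projection of $H_n$ onto $\Phi_n$. The elements $\Sq^I(x_1\cdots x_n)^{-1}$, for admissible $I=(a_1,\dots,a_n)$, form a basis of $\Phi_n$.
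\end{lemma}

This lemma belongs to the theory of the Steinberg idempotent \cite{MP,KuhnHecke}. We derive it from Theorem \ref{Known}$(a)$ in the appendix.

\begin{proof}[Proof of Theorem \ref{Splitting}]
Call a map $\rho\colon MT(n)\to X_n$ \emph{unital} if it is nonzero on $H^{-n}$. By Lemma \ref{Algebra}, a unital map induces an isomorphism from $H^*(X_n)$ onto $\Phi_n$.

If $\rho$ is unital, then $\rho\partial$ vanishes on $H^{-n}$; for $n=0$ this holds because $S^0$ has two points. By $(**)$, there is a map
\begin{equation}\label{kappa}
\kappa\colon BO(n+1)_+\longrightarrow M(n+1)\quad\text{with}\quad\delta\kappa=\rho\partial.
\end{equation}
Complete it to a map from the cofiber sequence \eqref{Cofiber} to \eqref{CofiberD}. The resulting map $MT(n+1)\to X_{n+1}$ is unital. Starting from $n=0$, we see that unital maps exist for all $n$.

We will twice use the following standard fact. Suppose that a spectrum is bounded below, its homology groups are finite $2$-groups, and a self-map $E$ is idempotent on mod $2$ cohomology. Then the spectrum is the wedge of the mapping telescopes of $E$ and $\Id-E$. The projection onto the first summand has the same effect on cohomology as $E$.

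\emph{Step 1: there are a unital map $\rho\colon MT(d)\to X_d$ and a map $j\colon X_d\to MT(d)$ with $j\rho\equiv\Id$.} Let $E=e_{i_l}\cdots e_{i_1}$, acting on $P^{\wedge d}$. By \eqref{ei}, $E^*=\varepsilon$ and $\mu E\equiv\mu$. Let $K$ be the telescope of $E$, with inclusion $\iota\colon K\to P^{\wedge d}$ and projection $\pi\colon P^{\wedge d}\to K$. The map $w=\Id-E+\iota\pi$ induces the identity on cohomology, so it is an equivalence. Since $\mu w\equiv\mu\iota\pi$, Proposition \ref{Lines} gives
\begin{equation}\label{ThroughK}
\Id\equiv\mu r\equiv(\mu\iota)\circ(\pi w^{-1}r).
\end{equation}
Choose a unital map $\rho_0\colon MT(d)\to X_d$. As $\iota^*$ maps $\Phi_d$ isomorphically onto $H^*(K)$, the map $\lambda=\rho_0\mu\iota\colon K\to X_d$ is an equivalence. Put $j=\mu\iota\lambda^{-1}$ and $\rho=\lambda\pi w^{-1}r$. Then $j\rho\equiv\Id$ by \eqref{ThroughK}. The sources of the $T_i$ have no cohomology in degree $-d$, so $\rho$ is unital.

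\emph{Step 2: the map $\kappa$ in \eqref{kappa}, for this $\rho$, has a right inverse.} The long exact cohomology sequences of \eqref{Cofiber} and \eqref{CofiberD} break up into short exact sequences. In the map between them, $H^*(X_{d+1})$ goes isomorphically onto $\Phi_{d+1}$, and $\rho^*$ is injective. Hence $\kappa^*$ is an isomorphism from $H^*(M(d+1))$ onto $\Phi_{d+1}\cap H^*(BO(d+1))$, the space of polynomials in $\Phi_{d+1}$.

The group $GL_{d+1}(\F_2)$ acts on $BO(1)^{d+1}$. So $\varepsilon$ is induced by a self-map of the reduced suspension spectrum of this space. Let $K'$ be its telescope. The image of $\varepsilon$ on polynomials is the space of polynomials in $\Phi_{d+1}$, and these have no constant term. Therefore
$$K'\longrightarrow BO(1)^{d+1}_+\longrightarrow BO(d+1)_+\xrightarrow{\ \kappa\ }M(d+1)$$
is an isomorphism on mod $2$ cohomology. The homology groups of both ends are finite $2$-groups, so it is an equivalence.

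\emph{Step 3.} Let $u\colon B_+\to MT(d)$ be given. By $(**)$ and Step 2, there is $v_0\colon B_+\to BO(d+1)_+$ with $\rho u=\delta\kappa v_0=\rho\partial v_0$. By Step 1,
$$u-\partial v_0\equiv j\rho(u-\partial v_0)=0.$$
This is the required formula.
\end{proof}

\section{Family Existence Theorem}\label{Section3}

From now on $d\geqslant6$. The classes $v_i$ in the splitting formula need not be represented by bundles of closed manifolds. They are represented by families of zigzags of cobordisms. To obtain metrics from them, we show that the relevant PSC cobordisms become invertible once surgeries are allowed.

Let $\mC_j^G$ be the $\infty$-category of closed $(j-1)$-manifolds and $j$-dimensional cobordisms, equipped with principal $G$-bundles. Write $\mC$ for the case $j=d$, $G=1$. By \cite{GMTW}, the Pontryagin--Thom construction gives an equivalence
\begin{equation}\label{GMTWeq}
\Omega_\emptyset|\mC_j^G|\simeq\Omega^\infty\big(BG_+\wedge MT(j)\big).
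\end{equation}
For $j=0$ this is the Barratt--Priddy--Quillen--Segal theorem. If $F$ is a closed $G$-manifold of dimension $d-j$, taking associated $F$-bundles defines a functor $\mC_j^G\to\mC$. The collapse map of an associated bundle is that of its base followed by the fiberwise collapse. So this functor induces $\Omega^\infty T_F$ under \eqref{GMTWeq}.

The space of $p$-simplices of $\mC$ is the moduli space of chains of $p$ composable cobordisms. Allow surgery sites in these cobordisms, let morphisms between chains fill sites, and take classifying spaces. This gives a semi-simplicial space $\mC^\sharp$. The same construction with PSC metrics, standard on the links, gives $\mP^\sharp$. Both satisfy the Segal condition, the second by Theorem \ref{GLC}$(a)$, and cylinders are quasi-units. They therefore define $\infty$-categories \cite{Haugseng}, with mapping spaces
\begin{equation}
\begin{aligned}
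\mC^\sharp(M_0,M_1)&=\mW(M_0\sqcup M_1),\\
\mP^\sharp\big((M_0,g_0),(M_1,g_1)\big)&=\mW^+(M_0\sqcup M_1,g_0\sqcup g_1).
\end{aligned}
\end{equation}
There are evident functors $\mC\to\mC^\sharp\leftarrow\mP^\sharp$. The endomorphism monoids of $\emptyset$ in $\mC^\sharp$ and $\mP^\sharp$ are $\mW$ and $\mW^+$.

The composite of a cobordism with its reflection is bordant to a cylinder relative to the boundary. Hence $\mC^\sharp$ is an $\infty$-groupoid, and $\mC\to\mC^\sharp$ factors through $|\mC|$. We obtain a map
\begin{equation}
\omega\colon\Omega^\infty MT(d)\longrightarrow\mW
\end{equation}
that takes sums to products. In $\mP^\sharp$, invertibility has to be proved. Note that reflection reverses composition, so it preserves invertibility.

\begin{lemma}\label{TorpedoInvertible}
Let $(Q\times D^c,h)$ be as in Theorem \ref{GLC}$(b)$, of dimension $d$. Then it is an invertible morphism from $\emptyset$ to $Q\times S^{c-1}$ in $\mP^\sharp$.
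\end{lemma}

\begin{proof}
By the Yoneda lemma, it suffices to show that precomposition is an equivalence on all mapping spaces of $\mP^\sharp$. It covers an equivalence of mapping spaces of the groupoid $\mC^\sharp$, so we may check this on homotopy fibers. Every path component of $\mC^\sharp(Q\times S^{c-1},M)$ contains a good manifold $W$. Since $c\geqslant3$, the manifold $(Q\times D^c)\cup W$ is good as well. By Theorem \ref{FiberTheorem}, the map on homotopy fibers is the extension of PSC metrics by $h$. This is an equivalence by Theorem \ref{GLC}$(b)$.
\end{proof}

Let $F$ have a $G$-invariant PSC metric. A metric and a connection on a cobordism $Y$ in $\mC_j^G$ determine a submersion metric on the associated $F$-bundle. By O'Neill's formula, its scalar curvature is $\scal_F+\scal_Y-|A|^2$, where $A$ is the integrability tensor. Call the data \emph{small} if they are products near the boundary and
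$$|\scal_Y|+|A|^2<\min\scal_F.$$
Enlarging the metric on $Y$ by a constant factor preserves smallness, and makes any compact family of data small. So the small data on any chain of cobordisms form a weakly contractible space. We obtain a functor
\begin{equation}
\Theta_F\colon\mC_j^G\longrightarrow\mP^\sharp
\end{equation}
that lifts $\mC_j^G\to\mC\to\mC^\sharp$.

\begin{prop}\label{Invertible}
Let $(F,G)$ be $(S^d,O(d+1))$ or $((\RP^2)^i,G_i)$ with $1\leqslant i\leqslant d/2$, carrying the round metric or the product of round metrics. Then $\Theta_F$ takes every morphism to an invertible morphism.
\end{prop}

\begin{proof}
For $F=S^d$, the values are disjoint unions of round spheres. These are joined to $\emptyset$ by $(-1)$-surgeries, so they are invertible.

For the other fibers, we first show that it suffices to treat the manifolds
\begin{equation}\label{Pieces}
S^{a-1}\times D^b,\qquad a+b=j+1,
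\end{equation}
with trivial $G$-bundles, regarded as morphisms starting at $\emptyset$. Two invertible morphisms from $\emptyset$ to the same object differ by disjoint union with an invertible element of $\pi_0\mW^+$. So if $\Theta_F$ inverts the morphisms \eqref{Pieces}, then a surgery on $Y$ over which the $G$-bundle extends changes $\Theta_F(Y)$ only by such an element. Both composites of $Y$ with its reflection are obtained from cylinders by such surgeries. Hence $\Theta_F(Y)$ has a left and a right inverse.

Let $F=\RP^2$, so that $j=d-2\geqslant4$. If $b\geqslant3$, then Lemma \ref{TorpedoInvertible} applies to \eqref{Pieces}. It also applies to $D^j$, and therefore $\Theta_F$ inverts the double $S^j$. If $b\leqslant2$, then $a\geqslant3$. The composite of $S^{a-1}\times D^b$ with the reflection of $D^a\times S^{b-1}$ is $S^j$. Since $\Theta_F$ inverts the last two morphisms, it inverts the first. This proves the proposition for $\RP^2$.

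Finally, let $F=(\RP^2)^i$. The image of \eqref{Pieces} is a Riemannian product $\RP^2\times Y$, where $Y=(\RP^2)^{i-1}\times S^{a-1}\times D^b$ is nonnegatively curved. Enlarging the metric on $Y$ gives a path of morphisms in $\mP^\sharp$, with varying target, that ends at $\Theta_{\RP^2}(Y)$. Invertibility is constant along paths, so the previous case applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainTheorem}]
Let $B$ be a CW complex. Call a class $u\colon B_+\to MT(d)$ \emph{liftable} if the map $\omega\circ u\colon B\to\mW$ lifts up to homotopy to the invertible components of $\mW^+$. Sums of liftable classes are liftable.

By Proposition \ref{Invertible}, each functor $\Theta_F$ considered there factors through $|\mC_j^G|$. Such factorizations are unique, so this one is compatible with the factorization of $\mC\to\mC^\sharp$. Taking endomorphisms of $\emptyset$ gives a homotopy commutative square
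\begin{equation}
\begin{array}{ccc}
\Omega^\infty\big(BG_+\wedge MT(j)\big)&\longrightarrow&\mW^+\\[2pt]
{\scriptstyle\Omega^\infty T_F}\big\downarrow&&\big\downarrow\\[2pt]
\Omega^\infty MT(d)&\xrightarrow{\ \omega\ }&\mW,
\end{array}
\end{equation}
whose upper map takes invertible values. So every class that factors through $\partial$ or through some $T_i$ is liftable. By Theorem \ref{Splitting}, all classes are liftable.

Now let $B$ be a CW model of $B\Diff(Z)$. It maps to $\mC(\emptyset,\emptyset)$, and hence to $\Omega_\emptyset|\mC|$. Call the resulting class $u$. By construction, $\omega\circ u$ is induced by the inclusion of the automorphism group of $Z$ in $\mS(\emptyset)$. Since $Z$ is good, Theorem \ref{FiberTheorem} identifies the homotopy pullback of $\mW^+\to\mW$ along $\omega\circ u$ with the fibration in $(b)$.

Let $\ell\colon B\to\mW^+$ be a lift with invertible values, and let $H$ be the homotopy fiber of $\mW^+\to\mW$ over $\emptyset$. The formula $(b,h)\mapsto\ell(b)\cdot h$ defines a map over $B$ from $B\times H$ to the homotopy pullback. It is an equivalence on each fiber, because $\ell(b)$ is invertible. This proves $(b)$.

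The space $H$ contains the empty manifold, so the fibration in $(b)$ has a section over $B$. Every $Z$-bundle is pulled back from the universal one, and hence has a continuous family of PSC metrics on its fibers. As PSC is an open condition, a fine partition of unity on the base makes this family smooth. This proves $(a)$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{BlowUp} and \ref{Moduli}]
If $Y$ is the fiber of $N$, then the blow-up is a smooth bundle with fiber $Y\#\RP^d$. For even $d$ this manifold is good, so Theorem \ref{MainTheorem}$(a)$ applies.

An orbit map is a connecting map of the fibration in Theorem \ref{MainTheorem}$(b)$, so it is trivial on homotopy groups. The group $\Diff_x(Z)$ acts freely on metrics, and its quotient is weakly equivalent to the Borel construction \cite{BHSW}. Pulling back the trivialization to $B\Diff_x(Z)$ gives the product decomposition.
\end{proof}

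\appendix
\section{Proofs of Lemma \ref{Cofinal} and Lemma \ref{Algebra}}

\begin{proof}[Proof of Lemma \ref{Cofinal}]
Choose $c\in\mU$, and choose disjoint parallel copies $c_1,c_2,\dots$ of $c$ inside its tubes. For a nonempty finite set $S$ of positive integers, the union $c_S$ of the corresponding copies belongs to $\mU$.

Fix an index set $\Lambda$, and let $U_\Lambda$ be the space of embeddings in $\mU$ indexed by $\Lambda$. It is a union of path components of the space of all such embeddings. Let $O_r\subset U_\Lambda$ be the open set of embeddings whose core spheres miss those of $c_r$. Since $2i<d$, multijet transversality shows that no member of a generic $k$-parameter family meets the cores of more than $k$ of the $c_r$. Hence $\bigcup_rO_r\to U_\Lambda$ is an equivalence.

Let $U_{\Lambda,S}\subset U_\Lambda$ consist of the embeddings disjoint from $c_S$. Shrinking the tubes and pushing them radially away from the cores of $c_S$ shows that $U_{\Lambda,S}\to\bigcap_{r\in S}O_r$ is an equivalence. A union of open sets is the homotopy colimit of their finite intersections, so
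\begin{equation}\label{Cover}
\hocolim_SU_{\Lambda,S}\xrightarrow{\ \simeq\ }U_\Lambda.
\end{equation}

Let $\mathcal T$ be the $\infty$-category of pairs $(e,S)$ with $e\in\mU$ disjoint from $c_S$, with inclusions in both variables as morphisms. Taking the homotopy colimit of \eqref{Cover} over $\Lambda$ shows that the projection $|\mathcal T|\to|\mU|$ is an equivalence. On the other hand, the natural transformations
$$e\subset e\cup c_S\supset c_S$$
show that this projection factors, up to homotopy, through the poset of the sets $S$. That poset is directed, hence contractible. So $|\mU|$ is weakly contractible.

For any $e\in\Conf_i(W)$, the category of objects of $\mU$ under $e$ is equivalent to
$$\{e'\in\Conf_i(W\setminus e):e\cup e'\in\mU\}.$$
This is nonempty by general position, and it is closed under isotopy and enlargement. By the first part it is weakly contractible. The statement on homotopy colimits follows from Quillen's Theorem A \cite[Theorem 4.1.3.1]{Lurie}.
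\end{proof}

\begin{proof}[Proof of Lemma \ref{Algebra}]
We first show that the $\varepsilon_i$ are idempotents satisfying the braid relations. Clearly $\varepsilon_i$ and $\varepsilon_k$ commute for $|i-k|\geqslant2$. For the other relations we may work in $GL_3(\F_2)$. Put $a=u_1$ and $b=u_2$, and let $c$ substitute $x_1+x_3$ for $x_1$. These involutions generate a group of order eight in which $c$ is central, and
$$ba=abc,\qquad\sigma_2a\sigma_2=c=\sigma_1b\sigma_1.$$
Write $A=1+a$, $B=1+b$, $C=1+c$ and $S_i=1+\sigma_i$. All of these have square zero. The product $U$ of $A,B,C$, in any order, is the sum of the eight group elements.

If $N$ is the sum of the six elements of $\langle\sigma_1,a\rangle$, then $S_1AS_1=S_1+N$ and $NA=0$. Thus $\varepsilon_1^2=\varepsilon_1$, or equivalently $S_1A\sigma_1A=S_1A$. Expanding the two inner factors $S_2$ and $S_1$ in $\varepsilon_1\varepsilon_2\varepsilon_1$ gives four terms:
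\begin{align*}
S_1ABA&=S_1ACb,&S_1AB\sigma_1A&=S_1A\sigma_1AC=S_1AC,\\
S_1A\sigma_2BA&=S_1\sigma_2U,&S_1A\sigma_2B\sigma_1A&=S_1\sigma_2\sigma_1U.
\end{align*}
Their sum is $\big(\sum_{\sigma\in\Sigma_3}\sigma\big)U$. Inverse transposition followed by conjugation with the longest permutation fixes this element and interchanges $\varepsilon_1$ and $\varepsilon_2$. Hence $\varepsilon_1\varepsilon_2\varepsilon_1=\varepsilon_2\varepsilon_1\varepsilon_2$.

It follows that $\varepsilon$ does not depend on the reduced word. Such a word can begin with any $\sigma_i$, so $\varepsilon_i\varepsilon=\varepsilon$ for all $i$. Therefore $\varepsilon$ is a projection onto the common fixed space of the $\varepsilon_i$. An element $\phi$ is fixed by $\varepsilon_i$ exactly when $\sigma_i\phi=\phi$ and $\phi=(1+\sigma_i)u_i\phi$. So the common fixed space is $\Phi_n$.

The space $\Phi_n$ contains $(x_1\cdots x_n)^{-1}$, and by \eqref{ei} it is closed under Steenrod squares. In view of Theorem \ref{Known}$(a)$, it remains to bound its dimension in each degree by the number of admissible sequences. Let $\phi\in\Phi_n$ be homogeneous and nonzero, with lexicographically largest monomial $x_1^{a_1-1}\cdots x_n^{a_n-1}$. It suffices to show that $(a_1,\dots,a_n)$ is admissible.

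Fix $i$, and write $p=a_i$ and $q=a_{i+1}$. We may assume $q\geqslant1$. The coefficient of $\prod_{k\neq i,i+1}x_k^{a_k-1}$ in $\phi$ is a homogeneous element $\psi(x,y)\in\Phi_2$ with leading monomial $x^{p-1}y^{q-1}$. By symmetry, $\psi=(xy)^{q-1}\chi$ for a polynomial $\chi$. With $z=x+y$, relation \eqref{ThreeTerm} reads
$$\psi(x,y)=z^{q-1}\big(x^{q-1}\chi(z,x)+y^{q-1}\chi(z,y)\big).$$
The bracket vanishes at $x=y$. Hence $\psi$ is divisible by $(xy)^{q-1}z^q$. Comparing degrees gives $p+q-2\geqslant3q-2$, that is, $p\geqslant2q$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} R. H. Bamler and B. Kleiner, Ricci flow and contractibility of spaces of metrics. {\it Preprint}, 2019, arXiv:1909.08710.

\bibitem{BG} J. C. Becker and D. H. Gottlieb, The transfer map and fiber bundles. {\it Topology} 14 (1975), 1--12.

\bibitem{BHSW} B. Botvinnik, B. Hanke, T. Schick and M. Walsh, Homotopy groups of the moduli space of metrics of positive scalar curvature. {\it Geom. Topol.} 14 (2010), 2047--2076.

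\bibitem{Chen} H. Chen, Positive scalar curvature on foliations: leafwise band width. {\it Preprint}, 2026, arXiv:2609.24786.

\bibitem{EF} J. Ebert and G. Frenck, The Gromov--Lawson--Chernysh surgery theorem. {\it Bol. Soc. Mat. Mex.} 27 (2021), arXiv:1807.06311.

\bibitem{ERW} J. Ebert and O. Randal-Williams, The positive scalar curvature cobordism category. {\it Duke Math. J.} 171 (2022), 2275--2406.

\bibitem{EW} J. Ebert and M. Wiemeler, On the homotopy type of the space of metrics of positive scalar curvature. {\it J. Eur. Math. Soc.} 26 (2024), arXiv:2012.00432.

\bibitem{Frenck} G. Frenck, The action of the mapping class group on metrics of positive scalar curvature. {\it Math. Ann.} 382 (2022), arXiv:1912.08613.

\bibitem{Fuhring} S. F\"uhring, Bordism and projective space bundles. {\it Preprint}, 2020, arXiv:2006.15394.

\bibitem{GMTW} S. Galatius, I. Madsen, U. Tillmann and M. Weiss, The homotopy type of the cobordism category. {\it Acta Math.} 202 (2009), 195--239.

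\bibitem{GRW} S. Galatius and O. Randal-Williams, Stable moduli spaces of high-dimensional manifolds. {\it Acta Math.} 212 (2014), 257--377.

\bibitem{Gromov} M. Gromov, Metric inequalities with scalar curvature. {\it Geom. Funct. Anal.} 28 (2018), 645--726.

\bibitem{GL} M. Gromov and H. B. Lawson, The classification of simply connected manifolds of positive scalar curvature. {\it Ann. Math.} 111 (1980), 423--434.

\bibitem{HSS} B. Hanke, T. Schick and W. Steimle, The space of metrics of positive scalar curvature. {\it Publ. Math. Inst. Hautes \'Etudes Sci.} 120 (2014), 335--367.

\bibitem{Haugseng} R. Haugseng, Segal spaces, spans, and semicategories. {\it Proc. Amer. Math. Soc.} 149 (2021), 961--975.

\bibitem{Hitchin} N. Hitchin, Harmonic spinors. {\it Adv. Math.} 14 (1974), 1--55.

\bibitem{KZ} T. Kashiwabara and H. Zare, Splitting Madsen--Tillmann spectra, II: The Steinberg idempotents and Whitehead conjecture. {\it Algebr. Geom. Topol.} 23 (2023).

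\bibitem{KKR} M. Krannich, A. Kupers and O. Randal-Williams, An $\mathbb{H}P^2$-bundle over $S^4$ with nontrivial $\widehat A$-genus. {\it C. R. Math. Acad. Sci. Paris} 359 (2021), 149--154.

\bibitem{Kuhn} N. J. Kuhn, A Kahn--Priddy sequence and a conjecture of G. W. Whitehead. {\it Math. Proc. Cambridge Philos. Soc.} 92 (1982), 467--483.

\bibitem{KuhnHecke} N. J. Kuhn, The modular Hecke algebra and Steinberg representation of finite Chevalley groups. {\it J. Algebra} 91 (1984), 125--141.

\bibitem{KP} N. J. Kuhn and S. B. Priddy, The transfer and Whitehead's conjecture. {\it Math. Proc. Cambridge Philos. Soc.} 98 (1985), 459--480.

\bibitem{LMS} L. G. Lewis, J. P. May and M. Steinberger, {\it Equivariant Stable Homotopy Theory}. Lecture Notes in Math. 1213. Springer-Verlag, Berlin, 1986.

\bibitem{Li} Y. Li, Cayley plane bundles, fibrewise positive scalar curvature, and the Witten genus. {\it Preprint}, 2026, arXiv:2611.37920.

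\bibitem{Lurie} J. Lurie, {\it Higher Topos Theory}. Ann. of Math. Stud. 170. Princeton Univ. Press, Princeton, NJ, 2009.

\bibitem{MW} I. Madsen and M. Weiss, The stable moduli space of Riemann surfaces: Mumford's conjecture. {\it Ann. Math.} 165 (2007), 843--941.

\bibitem{MP} S. A. Mitchell and S. B. Priddy, Stable splittings derived from the Steinberg module. {\it Topology} 22 (1983), 285--298.

\bibitem{Perlmutter} N. Perlmutter, Parametrized Morse theory and positive scalar curvature. {\it Preprint}, 2017.

\bibitem{Song} C. Song, A product formula for family indices and family band width estimates. {\it Preprint}, arXiv, July 2025.

\bibitem{Stolz} S. Stolz, Simply connected manifolds of positive scalar curvature. {\it Ann. Math.} 136 (1992), 511--540.

\bibitem{Walsh} M. Walsh, Metrics of positive scalar curvature and generalised Morse functions, Part I. {\it Mem. Amer. Math. Soc.} 209 (2011), no. 983.

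\end{thebibliography}
\end{document}
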